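\documentclass[11pt,reqno]{amsart}

\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\mc}[1]{{\mathcal #1}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\sfp}{\mathsf{p}}

\begin{document}

\title[Gaps between domains in two-species annihilation]{The gap between domains in one dimensional two-species annihilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Random walks of two types on $\bb Z$, which annihilate on contact and start with equal densities, segregate into domains of length $t^{1/2}$. Inside a domain the particles are at distance $t^{1/4}$. Leyvraz and Redner predicted in 1991 that the empty gap between adjacent domains defines a third length, $t^{3/8}$. We prove that the mean gap is asymptotic to a constant times $t^{3/8}$, and that on this scale the spacings around a typical gap converge in law. The limit is a random vector that does not depend on the density, dilated by an explicit independent factor. The same vector describes, on the scale $t^{1/4}$, the inner structure of the front between two initially separated species. The proof uses the conserved field to remove the random translation of a front, and shows by a coupling that the rest of the configuration forgets its past.
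\end{abstract}

\maketitle

\section{Introduction}
\label{sec:1}

The irreversible reaction $A+B\to\emptyset$ between two diffusing species is modelled by random walks of two types, which annihilate in pairs when they meet. The reaction does not change the difference $\eta$ between the local numbers of $A$ and $B$ particles. If the species have the same mobility, $\eta$ solves a heat equation with a conservative noise. Formally,
\begin{equation}
\label{spde}
\partial_t\eta=\Delta\eta+\nabla\big(\sqrt{2|\eta|}\,\dot W\big)\;,
\end{equation}
with $\dot W$ a space-time white noise.

Suppose that the two species are initially mixed at random, with equal densities. Ovchinnikov and Zeldovich \cite{OZ} and Toussaint and Wilczek \cite{TW} observed that in low dimension the initial fluctuations of $\eta$ govern the long time behavior. Bramson and Lebowitz \cite{BL1,BL2} proved this. In one dimension the density decays like $t^{-1/4}$, and on the scale $t^{1/2}$ the rescaled densities of the two species converge to the positive and negative parts of a smooth Gaussian field. The line thus splits into domains, each dominated by one species.

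The reactions take place at the boundaries of these domains, which the limit above reduces to points. On the basis of a scaling argument and of simulations, Leyvraz and Redner \cite{LR1,LR2} predicted that the last particle of a domain and the first particle of the next are on average at distance $t^{3/8}$. The exponent can be understood from the steady state maintained by two opposite currents of size $J$, see \cite{BR,CD,LC}. In that state the density at distance $x$ from the front is about $J|x|$, so the closest particles lie at distance $J^{-1/2}$. At a domain boundary $J\approx t^{-1/4}/t^{1/2}$, and $J^{-1/2}\approx t^{3/8}$.

The same argument applies when the species initially occupy opposite half lines, the setting of G\'alfi and R\'acz \cite{GR}. There $J\approx t^{-1/2}$, and the simulations in \cite{ALHS,C} indicate that the gap, divided by $t^{1/4}$, has a limit law. We know of no published proof of either prediction.

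One difficulty is that the front does not stay in place. Each dyadic time scale of the noise in \eqref{spde} displaces it by about $J^{-1/2}$. Barkema, Howard and Cardy \cite{BHC} therefore distinguish the wandering of the front from its intrinsic width, and predict that the first exceeds the second by a diverging logarithmic factor. To see the gap one has to follow the front with a precision better than the size of its fluctuations.

We do this with an idea taken from the work of Bertini, Brassesco and Butt\`a \cite{BBB} on a kink of the stochastic Cahn-Hilliard equation. That dynamics is also conservative and has no spectral gap. They show that the growing part of the fluctuation field is a pure translation of the kink, whose amplitude is computed with a heat kernel, and that a much smaller remainder is left once the kink is recentered. For the particle system, the translation is read from the heat evolution of $\eta$. Given two fronts with nearly the same current, we shift them so that their heat evolutions vanish at nearly the same point at the final time. We then couple them so that their difference is again an annihilating system. The shift has removed the one mode of the difference that would survive near the front, and we prove that the two configurations end up \emph{identical} there with high probability. The errors are summable over dyadic scales. This yields tightness and convergence together, although each a priori estimate loses a small power.

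In this way we prove the prediction of Leyvraz and Redner in the sharp form
\[
\text{mean gap at time } t\;\sim\; c\,\rho^{-1/4}\,t^{3/8}\;,
\]
where $\rho$ is the initial density. We also obtain the limit law of the spacings around the gap, for mixed and for separated initial conditions. The limit is characterized through annihilating Brownian motions. We do not compute it in closed form, and in particular we do not decide whether the Rayleigh law fitted in \cite{C} is exact. The equality of the jump rates is essential to our argument.

Two further tools are borrowed. The lower bound on the number of reactions obtained by pairing particles in a box goes back to \cite{BL1}. The description of the discrepancies between two coupled systems as random walks is also known, see \cite{BL1,CRS}.

\section{Notation and results}
\label{sec:2}

Particles of types $A$ and $B$ move on $\bb Z$, each jumping to each neighboring site at rate one. When a particle jumps to a site occupied by the other type, it is removed together with one particle of that site. We denote by $\eta_t(x)$ the number of $A$ particles minus the number of $B$ particles at $x$ at time $t$. We consider two initial conditions, both with independent sites.
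\begin{itemize}
\item \emph{Mixed}: each $\eta_0(x)$ is the difference of two independent Poisson variables with mean $\rho>0$.
\item \emph{Separated}: $\eta_0(x)$ is Poisson with mean $\rho_A>0$ for $x<0$, and $-\eta_0(x)$ is Poisson with mean $\rho_B>0$ for $x\ge0$.
\end{itemize}

A \emph{wall} is a pair $X_0<X_1$ of consecutive occupied sites which carry opposite types. Its \emph{gap} is the real interval $[X_0,X_1]$. Given a wall, we list the positions of all particles, with multiplicity, as $\dots\le X_{-1}\le X_0<X_1\le X_2\le\dots$. We fix an arbitrary integer $m\ge0$ and call
\[
\gamma=(\gamma_i)_{|i|\le m}\;,\qquad \gamma_i=X_{i+1}-X_i\;,
\]
the \emph{spacings} of the wall. Thus $\gamma_0$ is the length of the gap.

In the separated case there is one wall at each time, and $\gamma(t)$ denotes its spacings. In the mixed case, let $n_t$ be the probability that at time $t$ there is a wall with $X_0=0$. Then $\gamma(t)$ denotes the spacings of this wall, conditioned on its existence. So $n_t$ is the density of walls, and $\gamma(t)$ describes a typical wall.

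Set $\phi_s(u)=(4\pi s)^{-1/2}\rme^{-u^2/4s}$. Let $G$ be the centered stationary Gaussian process on $\bb R$ with covariance $\bb E\,G(0)G(u)=2\rho\,\phi_2(u)$. We write $\Longrightarrow$ for convergence in law.

\begin{theorem}
\label{t1}
There is a random vector $\gamma^*=(\gamma^*_i)_{|i|\le m}$ such that, for every $\rho>0$, the process with mixed initial condition satisfies the following as $t\to\infty$.
\begin{itemize}
\item[\rm(i)] $\sqrt t\,n_t\to\frac1{2\pi}$. The positions of the walls, divided by $\sqrt t$, converge in law as a point process to the zeros of $G$.
\item[\rm(ii)] If $Z$ is an exponential variable of mean one, independent of $\gamma^*$, then
\[
t^{-3/8}\,\gamma(t)\Longrightarrow(8\pi)^{1/8}\,(\rho Z)^{-1/4}\,\gamma^*\;.
\]
\item[\rm(iii)] The mean gap satisfies
\[
t^{-3/8}\,\bb E\,\gamma_0(t)\longrightarrow(8\pi)^{1/8}\,\Gamma(3/4)\,\rho^{-1/4}\,\bb E\,\gamma_0^*\in(0,\infty)\;.
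\]
\end{itemize}
\end{theorem}

To describe $\gamma^*$, take a Poisson process on $\bb R$ with intensity $|y|\,\rmd y$. Give type $A$ to its negative points and type $B$ to its positive points. Let the points move as independent Brownian motions with generator $\partial_y^2$, with opposite types annihilating on contact. Only finitely many of them can react in a bounded time, so this system is well defined. Let $\gamma^{0,T}$ be the spacings of its wall at time $T$.

\begin{theorem}
\label{t2}
The entries of $\gamma^*$ are almost surely positive and have moments of all orders. The vector $\gamma^*$ is obtained in each of the following two ways.
\begin{itemize}
\item[\rm(i)] For $T\ge1$, the total variation distance between the laws of $\gamma^{0,T}$ and $\gamma^*$ is at most $CT^{-1/64}$.
\item[\rm(ii)] For the separated initial condition, define $\alpha$ by $\int_{-\infty}^\alpha\phi_1=\rho_A/(\rho_A+\rho_B)$, and set $j=(\rho_A+\rho_B)\phi_1(\alpha)$. Then
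\[
j^{1/2}\,t^{-1/4}\,\gamma(t)\Longrightarrow\gamma^*\qquad\text{as }t\to\infty\;,
\]
with convergence of all moments.
\end{itemize}
\end{theorem}

We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ when both $a\lesssim b$ and $b\lesssim a$. Constants may depend on $m$, on the initial densities and on the fixed parameters $p,q,\epsilon,\delta,L$ that appear below. They never depend on the lattice spacing or on the length and time scales. The norm of $L^p(\bb P)$ is $\|\cdot\|_p$, and $f^\pm$ are the positive and negative parts of $f$.

Section \ref{sec:3} contains the coupling and two basic inequalities. In Section \ref{sec:4} we show that walls occur only where the heat evolution of $\eta$ is small. The comparison of two recentered fronts is in Section \ref{sec:5}. We construct $\gamma^*$ in Section \ref{sec:6} and complete the proofs of both theorems in Section \ref{sec:7}. Two lemmas are proved in Appendix \ref{sec:A}.

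\section{The conserved field}
\label{sec:3}

\subsection{Scaling and local averages}

It is convenient to measure lengths in units of the expected gap. We therefore let the particles move on $h\bb Z$, with $0<h\le1$, and jump to each neighbor at rate $h^{-2}$. For a function on $h\bb Z$ we set $\int f=h\sum_yf(y)$, and define convolutions accordingly. From now on $\eta(y)$ is the signed number of particles at $y$ divided by $h$. Thus $\eta^+$ and $\eta^-$ are the densities of $A$ and $B$ particles. We denote by $\nabla$ either of the two difference quotients, and by $P_sf=\sfp_s*f$ the semigroup of one walk.

For $\ell\ge1$, let $\theta_\ell(y)$ be the multiple of $(1-|y|/\ell)^+$ with $\int\theta_\ell=1$. We also set
\[
k_\ell(y)=\ell^{-1}\rme^{-\sqrt{|y|/\ell}}\;,\qquad [f]_\ell=k_\ell*f\;.
\]
These weights decay faster than any power. They are stable under convolution, because $\sqrt a+\sqrt b\ge\sqrt{a+b}+\frac12\sqrt{\min(a,b)}$ for $a,b\ge0$. For $f\ge0$ and $1\le\ell\le\Lambda$ we have
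\begin{equation}
\label{W1}
\begin{gathered}
\big[[f]_\ell\big]_\Lambda\asymp[\theta_\ell*f]_\Lambda\asymp[f]_\Lambda\;,\qquad [f]_\ell\le\frac\Lambda\ell\,[f]_\Lambda\;,\\
[f]_\Lambda(y+z)\le\rme^{\sqrt{|z|/\Lambda}}\,[f]_\Lambda(y)\;.
\end{gathered}
\end{equation}
The standard bounds on the random walk kernel, whose tails are exponential on the diffusive scale, give
\begin{equation}
\label{W2}
\begin{aligned}
[P_sf]_\Lambda&\lesssim[f]_\Lambda&&\text{if }s\lesssim\Lambda^2\;,\\
|\nabla^i\sfp_s|&\lesssim\Lambda^{-i}k_\Lambda&&\text{if }s\asymp\Lambda^2\;,\ i=0,1,2\;.
\end{aligned}
\end{equation}
We often use \eqref{W1} and \eqref{W2} without comment.

\subsection{The coupling}

A finite system can be realized by giving each particle an independent walk, its \emph{free path}, which it follows until it is annihilated. In particular,
\begin{equation}
\label{dom}
\bb E\,\eta^\pm_{s+\tau}\le P_\tau\,\bb E\,\eta^\pm_s\;.
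\end{equation}

\begin{lemma}
\label{diff}
Two copies $\eta,\eta'$ of the process can be coupled so that $\zeta=\eta-\eta'$ is a copy of the process started from $\eta_0-\eta_0'$.
\end{lemma}

\begin{proof}
At a site $y$ where $\eta$ and $\eta'$ have the same sign, let $h\min(|\eta(y)|,|\eta'(y)|)$ pairs of particles, one from each system, jump together. Let all other particles jump alone. Both marginals have the right rates, and joint jumps do not change $\zeta$. At each site $y$ exactly $h|\zeta(y)|$ particles jump alone. Each of their jumps moves one unit of $h\zeta$, with the sign of $\zeta(y)$, to the neighboring site. These are the transitions of the annihilating system.
\end{proof}

By \eqref{dom}, $\bb E|\eta_s-\eta'_s|\le P_s|\eta_0-\eta_0'|$. Hence the process and the coupling extend to initial data of polynomial growth, as limits of finite truncations; see also \cite{BL1,CRS}. It suffices to prove the next two lemmas for finite systems, since domination by the free paths allows one to pass to the limit.

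\subsection{Noise and reactions}

The first inequality controls the noise by the density.

\begin{lemma}
\label{mart}
Let $\ell\ge1$, $\theta\in\{\theta_\ell,\sfp_{\ell^2}\}$ and $\sigma=\sigma(\tau)=\max(\ell,\frac12\sqrt\tau)$. For $p\ge2$,
\begin{equation}
\label{M}
\big\|\theta*(\eta_s-P_s\eta_0)(y)\big\|_p^2\lesssim\int_0^s\frac{\rmd\tau}{\sigma^3}\,\big\|[\,|\eta_{s-\tau}|\,]_\sigma(y)\big\|_{p/2}+\ell^{-4}\;.
\end{equation}
For $p=2$ the last term can be omitted.
\end{lemma}

\begin{proof}
Reactions do not change $\eta$, so $u\mapsto(P_{s-u}\theta)*\eta_u(y)$ is a martingale on $[0,s]$. By \eqref{W1} and \eqref{W2}, $|\nabla P_\tau\theta|\lesssim\sigma^{-1}k_\sigma$. The jumps of the martingale are thus $O(\ell^{-2})$. At time $u=s-\tau$ its predictable bracket grows at a rate at most $C\sigma^{-3}[\,|\eta_u|\,]_\sigma(y)$. For $p=2$ this is the claim. For $p>2$ we use Burkholder's inequality \cite{Bu,LLP}: a martingale $M$ started at zero, with jumps bounded by $b$, satisfies $\|M_s\|_p^2\le C_p(\|\langle M\rangle_s\|_{p/2}+b^2)$.
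\end{proof}

The second inequality controls the density by the conserved field. Set $\chi_p=0$ for $p=1$ and $\chi_p=1$ for $p>1$. The proof is in Appendix \ref{sec:A}.

\begin{lemma}
\label{react}
Let $p\ge1$ and $1\le\ell\le\Lambda$. If $\tau\asymp\Lambda^2$, or if $\tau\lesssim\Lambda^2$ and $\ell=\Lambda$, then
\begin{equation}
\label{D}
\big\|[\eta^-_{s+\tau}]_\ell(y)\big\|_p\lesssim\big\|[\eta^-_s]_\Lambda(y)\big\|_p+\chi_p\;.
\end{equation}
If $\ell^2\le S\le\Lambda^2$, then
\begin{equation}
\label{A}
\begin{split}
\big\|[\eta^-_{s+S}]_\Lambda(y)\big\|_p&\lesssim\frac{\ell^2}S\,\big\|[\eta^-_s]_\Lambda(y)\big\|_p\\
&\quad+\sup_{s\le u\le s+S}\big[\,\|(\theta_\ell*\eta_u)^-\|_p\,\big]_\Lambda(y)+\chi_p\;.
\end{split}
\end{equation}
By symmetry, both bounds also hold with absolute values in place of negative parts.
\end{lemma}

\section{Location of the walls}
\label{sec:4}

In this section $N,K\ge1$, and the process starts from a deterministic configuration $\xi$ such that
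\begin{equation}
\label{mass}
[\,|\xi|\,]_N\le Nw\;,\qquad w(y)=K\Big(1+\frac{|y|}N\Big)\;.
\end{equation}
Constants do not depend on $N$, $K$ or $\xi$. Set $v_s=P_s\xi$. By \eqref{W2},
\begin{equation}
\label{lip}
|\nabla v_s|\lesssim w\;,\qquad|\partial_sv_s|\lesssim w/N\qquad\text{for }s\in[N^2/8,N^2]\;.
\end{equation}
Hence, if $s,u$ lie in this interval, $1\le\sigma\le N$ and $|s-u|\le4\sigma^2$, then
\begin{equation}
\label{avg}
[\,|v_u|\,]_\sigma\lesssim|v_s|+\sigma w\;,\qquad[w]_\sigma\lesssim w\;.
\end{equation}

\begin{proposition}
\label{apriori}
Let $p\ge2$ and $\epsilon>0$. For $s\in[N^2/4,N^2]$, $1\le\ell\le N$ and $\theta\in\{\theta_\ell,\sfp_{\ell^2}\}$, at every point of $h\bb Z$,
\begin{align}
\label{dens}
\big\|[\,|\eta_s|\,]_1\big\|_p&\lesssim N^\epsilon\,(|v_s|+w)\;,\\
\label{noise}
\big\|\theta*(\eta_s-v_s)\big\|_p^2&\lesssim N^\epsilon\,(|v_s|/\ell+w)\;.
\end{align}
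\end{proposition}

\begin{proof}
Let $1\le\Lambda\le N$ and $a\in[\frac18,\frac14)$. Say that $(\Lambda,a)$ is admissible if, for every $p$,
\[
\big\|[\,|\eta_s|\,]_1\big\|_p\lesssim|v_s|+\Lambda w\qquad\text{for }s\in[aN^2,N^2]\;.
\]
By \eqref{D} and \eqref{mass}, $(N,\frac18)$ is admissible.

Suppose that $(\Lambda,a)$ is admissible. Fix $a'>a$ and apply \eqref{M} at a time $s\ge a'N^2$. When $s-\tau\ge aN^2$, the norm in the integral is $O(|v_s|+(\Lambda+\sigma)w)$, by \eqref{W1} and \eqref{avg}. Otherwise $\sigma\asymp N$, and the norm is $O(Nw)$ by \eqref{D}. Integration gives
\begin{equation}
\label{noise1}
\big\|\theta*(\eta_s-v_s)\big\|_p^2\lesssim\frac{|v_s|+\Lambda w}\ell+w\log(2N)\;,\qquad s\in[a'N^2,N^2]\;.
\end{equation}
This already proves the proposition for bounded $N$. We now take $N$ large and $\epsilon<\frac12$.

Suppose in addition that $\Lambda\ge N^{2\epsilon}$. Put $\Lambda'=\Lambda N^{-\epsilon}$ and $\ell=\Lambda N^{-2\epsilon}$. Since $w\ge1$ and $\Lambda'\ge N^\epsilon$, \eqref{noise1} implies
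\[
\|\theta_\ell*\eta_u\|_p\lesssim|v_u|+\Lambda'w\qquad\text{for }u\ge a'N^2\;.
\]
Fix $a''>a'$ and let $s\ge a''N^2$. Apply \eqref{A} on the scale $\Lambda'$ from time $s-2\Lambda'^2$ to time $s-\Lambda'^2$, and then \eqref{D} up to time $s$. With \eqref{avg} we get
\[
\big\|[\,|\eta_s|\,]_1\big\|_p\lesssim N^{-2\epsilon}(|v_s|+\Lambda w)+|v_s|+\Lambda'w\;.
\]
Thus $(\Lambda N^{-\epsilon},a'')$ is admissible. After at most $1/\epsilon$ steps, with small enough increments of $a$, we reach an admissible pair with $\Lambda\le N^{2\epsilon}$ and $a<\frac14$. As $\epsilon$ is arbitrary, \eqref{dens} follows, and \eqref{noise1} gives \eqref{noise}.
\end{proof}

We next show that the minority species is absent wherever $v$ is large.

\begin{proposition}
\label{minor}
Let $\delta\in(0,1)$, $q>0$ and $s\in[N^2/2,N^2]$. Let $y\in h\bb Z$ satisfy $w(y)\le N$ and $v_s(y)\ge N^\delta w(y)$. Then, with probability $1-O(N^{-q})$, the interval $[y-1,y+1]$ contains at time $s$ at least one $A$ particle and no $B$ particle. The symmetric statement holds if $v_s(y)\le-N^\delta w(y)$.
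\end{proposition}

\begin{proof}
We may assume that $N$ is large. Let $V=v_s(y)$, so that $V\ge N^\delta$. By \eqref{lip} there is $c>0$ such that $|v_u(y')-V|\le V/2$ when $|y'-y|\le2cN^\delta$ and $0\le s-u\le N$. By \eqref{noise}, $\theta_1*(\eta_s-v_s)(y)$ has $L^p$ norm $O(N^\epsilon V^{1/2})$. So $\theta_1*\eta_s(y)>0$ with the required probability, and this gives an $A$ particle.

Now take $\Lambda=N^{\delta/2}$ and $\ell=N^{\delta/4}$. For $|y'-y|\le cN^\delta$ and $u$ as above,
\[
\bb E\,(\theta_\ell*\eta_u(y'))^-\le\frac{\|\theta_\ell*(\eta_u-v_u)(y')\|_p^p}{(V/2)^{p-1}}\lesssim N^{\epsilon p}\,V^{1-p/2}\;.
\]
For small $\epsilon$ and large $p$ this is $O(N^{-q-1})$. At the other points $y'$ the left side is $O(Nw(y'))$ by \eqref{dom}. Their total contribution to an average on the scale $\Lambda$ around $y$ is smaller than any power of $N$. By \eqref{A} with $p=1$, the function $\beta(u)=\bb E[\eta_u^-]_\Lambda(y)$ therefore satisfies
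\[
\beta(u+\Lambda^2)\lesssim N^{-\delta/2}\beta(u)+N^{-q-1}\;,\qquad s-N\le u\le s-\Lambda^2\;.
\]
Since $\beta\lesssim N^2$, a bounded number of iterations gives $\beta(s)\lesssim N^{-q-1}$. The mean number of $B$ particles in $[y-1,y+1]$ is at most $C\Lambda\beta(s)$.
\end{proof}

\section{Stability of the front}
\label{sec:5}

Write $\iota(y)=y$. The profile $-\iota$ is invariant under $P_s$, and represents a front with unit current. Adding a constant to it is the same as translating it. Given $R\ge1$, we say that a configuration $\eta$ is \emph{$R$-flat} if
\begin{equation}
\label{flat}
[\,|\eta|\,]_R(0)\le R^{33/32}\;,\qquad\big[\,|P_S\eta+\iota|\,\big]_R(0)\le R^{1/8}\;,\qquad S=R^{7/4}\;.
\end{equation}
Its \emph{center} $z$ is a point of $h\bb Z$ closest to the number $P_{R^2}\eta(0)$. This is the position of the front at time $R^2$, as predicted by the heat equation.

\begin{proposition}
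\label{stab}
Let $h\le1/R$, and let $\eta_0,\eta_0'$ be $R$-flat, with centers $z,z'$. Then $|z|+|z'|\lesssim R^{1/8}$. Moreover, the two processes can be coupled so that, with probability $1-O(R^{-1/20})$,
\[
\eta_{R^2}(z+y)=\eta'_{R^2}(z'+y)\qquad\text{for all }|y|\le R^{1/20}\;.
\]
\end{proposition}

\begin{proof}
We may assume that $R$ is large. Set
\[
\ell=R^{1/2}\;,\qquad\Lambda=R^{3/4}\;,\qquad\omega(y)=\rme^{\sqrt{|y|/R}}\;.
\]
Note that $[\omega]_\sigma\lesssim\omega$ for $1\le\sigma\le R/2$. Apply Lemma \ref{diff} to the shifted configurations, so that $\zeta_s=\eta_s(z+\cdot)-\eta'_s(z'+\cdot)$ is an annihilating system. We shall prove that
\begin{equation}
\label{goal}
\bb E|\zeta_{R^2}(y)|\lesssim R^{-1/10}\qquad\text{for }|y|\le\Lambda\;.
\end{equation}
The mean number of particles of $\zeta_{R^2}$ in $[-R^{1/20},R^{1/20}]$ is then $O(R^{-1/20})$, which is the claim.

\smallskip\noindent\emph{The mean of $\zeta$.}
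Let $e_s=P_s\eta_0+\iota$, and define $e_s'$ in the same way. For $s\ge S$ we have $e_s=P_{s-S}e_S$. So \eqref{flat} and \eqref{W2} give
\begin{equation}
\label{es}
|\nabla^ie_s|\lesssim R^{1/8-i}\,\omega\;,\qquad s\in[R^2/2,R^2]\;,\quad i=0,1,2\;.
\end{equation}
In particular $|z|\lesssim R^{1/8}$, and likewise for $z'$. Moreover,
\[
P_s\zeta_0(y)=\big(e_s(z+y)-z\big)-\big(e'_s(z'+y)-z'\big)\;.
\]
By \eqref{flat} it follows that
\begin{equation}
\label{mean1}
[\,|P_s\zeta_0|\,]_R(0)\lesssim R^{1/8}\;,\qquad s\in[S,R^2]\;.
\end{equation}
The choice of the centers gives more near the final time. We have $|e_{R^2}(0)-z|\le h$. For $s\in[R^2-2\Lambda^2,R^2]$, \eqref{es} and the heat equation then yield
\[
|e_s(z+y)-z|\lesssim R^{1/8}\Big(\frac{|y|+|z|}R+\frac{\Lambda^2}{R^2}\Big)\omega(y)+h\;.
\]
Therefore
\begin{equation}
\label{mean2}
[\,|P_s\zeta_0|\,]_\Lambda(0)\lesssim R^{-1/8}\;,\qquad s\in[R^2-2\Lambda^2,R^2]\;.
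\end{equation}

\smallskip\noindent\emph{The density of $\zeta$ on the scale $R$.}
Let $\mu(s)=\bb E[\,|\zeta_s|\,]_R(0)$, and let $V_s(y)$ be the variance of $\theta_\ell*\zeta_s(y)$. By \eqref{flat} and \eqref{dom}, $\mu(s)\lesssim R^{33/32}$ for $s\le R^2$. Averaging \eqref{M} with $p=2$, we find
\[
[V_s]_R(0)\lesssim R^{33/32}/\ell=R^{17/32}\;.
\]
Also,
\begin{equation}
\label{split}
\bb E|\theta_\ell*\zeta_s|\le\theta_\ell*|P_s\zeta_0|+V_s^{1/2}\;.
\end{equation}
Apply \eqref{A} with $p=1$, on the scale $R$, from time $S$ to time $2S$. By \eqref{mean1} and Jensen's inequality,
\[
\mu(2S)\lesssim R^{-3/4}R^{33/32}+R^{1/8}+R^{17/64}\lesssim R^{9/32}\;.
\]
From \eqref{dom} we conclude that
\begin{equation}
\label{mu}
\begin{aligned}
\mu(s)&\lesssim R^{9/32}&&\text{for }s\in[2S,R^2]\;,\\
\bb E|\zeta_s|&\lesssim R^{9/32}\,\omega&&\text{for }s\in[R^2/4,R^2]\;.
\end{aligned}
\end{equation}

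\smallskip\noindent\emph{The density of $\zeta$ near the origin.}
The smaller density produces a smaller noise. For $s\in[R^2/2,R^2]$, split the integral in \eqref{M} according to whether $s-\tau$ lies in $[0,2S]$, in $[2S,R^2/4]$ or in $[R^2/4,s]$. In the first two ranges $\sigma\in[R/4,R/2]$. Hence, by \eqref{mu},
\[
V_s\lesssim\big(R^{-3}S\,R^{33/32}+R^{-1}R^{9/32}+\ell^{-1}R^{9/32}\big)\,\omega\lesssim R^{-7/32}\,\omega\;.
\]
Apply \eqref{A} again with $p=1$, now on the scale $\Lambda$, from time $R^2-2\Lambda^2$ to time $R^2-\Lambda^2$. By \eqref{mu}, \eqref{split} and \eqref{mean2},
\[
\bb E[\,|\zeta_{R^2-\Lambda^2}|\,]_\Lambda(0)\lesssim R^{-1/2}R^{9/32}+R^{-1/8}+R^{-7/64}\lesssim R^{-1/10}\;.
\]
Using \eqref{dom} and \eqref{W2} over the remaining time $\Lambda^2$, we obtain \eqref{goal}.
\end{proof}

\section{The vector $\gamma^*$}
\label{sec:6}

Let $\bar\eta$ be the process on $h\bb Z$ which starts with independent Poisson numbers of particles, with mean $h|y|$ at the site $y$. The particles are of type $A$ for $y<0$ and of type $B$ for $y>0$. Then $\bb E\,\bar\eta_s=-\iota$, and there is exactly one wall at each time. Denote by $\gamma^{h,T}$ its spacings at time $T$. Let $D_T$ be the largest distance from the origin of the corresponding particles $X_{-m},\dots,X_{m+1}$.

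\begin{lemma}
\label{ref}
The following bounds hold uniformly in $h$.
\begin{itemize}
\item[\rm(i)] $\|D_T\|_p\lesssim T^\epsilon$ for $T\ge1$, $p\ge1$ and $\epsilon>0$.
\item[\rm(ii)] For $R\ge1$ and $0\le s\le3R^2$, the configuration $\bar\eta_s$ is $R$-flat with probability $1-O(R^{-1/32})$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $N=\sqrt T$. The least $K\ge1$ for which $\bar\eta_0$ satisfies \eqref{mass} has bounded moments. Indeed, by \eqref{W1} it suffices to test \eqref{mass} at points spaced by about $N$, where Poisson tail bounds apply. The variable $P_T\bar\eta_0(y)+y$ is a centered Poisson integral of a bounded function, with variance $O(1+|y|/N)$. Applying \eqref{noise} conditionally on $\bar\eta_0$, we get
\[
\|\theta_1*\bar\eta_T(y)+y\|_p\lesssim T^\epsilon|y|^{1/2}\;,\qquad|y|\ge1\;.
\]
Let $r\in h\bb Z$ be larger than a constant depending on $m$. Suppose that $\theta_1*\bar\eta_T(-r)\ge r/2$ and $\theta_1*\bar\eta_T(r)\le-r/2$. Then there are $m+1$ particles of type $A$ within distance one of $-r$, and $m+1$ of type $B$ within distance one of $r$. All $A$ particles lie to the left of all $B$ particles, so $D_T\le r+1$. Hence $\bb P(D_T>r+1)\lesssim(T^\epsilon r^{-1/2})^p$ for all $p$ and $\epsilon$, and (i) follows.

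(ii) By \eqref{dom}, $\bb E|\bar\eta_u(y)|\lesssim R+|y|$ for $u\le3R^2$. The variable $P_S\bar\eta_s(y)+y$ is centered. The initial Poisson fluctuations and the martingale in \eqref{M} each contribute $O((R+|y|)/\sqrt S)$ to its variance. The two quantities bounded in \eqref{flat} therefore have means $O(R)$ and $O(R^{1/16})$. Markov's inequality concludes the proof.
\end{proof}

\begin{lemma}
\label{compare}
Let $h\le1/R$, and let $\eta_0$ be $R$-flat with center $z$. There is a coupling of $\eta$ and $\bar\eta$ such that the following holds with probability $1-O(R^{-1/32})$. Exactly one gap of $\eta_{R^2}$ is contained in $[z-R^{1/20},z+R^{1/20}]$, this gap lies within distance $R^{1/40}$ of $z$, and its spacings equal $\gamma^{h,R^2}$.
\end{lemma}

\begin{proof}
Use Proposition \ref{stab} on the event that $\bar\eta_0$ is $R$-flat, and any coupling otherwise. The center $z'$ of $\bar\eta_0$ has bounded second moment. By Lemma \ref{ref}(i), $D_{R^2}+|z'|\le R^{1/40}$ with probability $1-O(R^{-1/20})$. The claim follows from Lemma \ref{ref}(ii).
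\end{proof}

\begin{proposition}
\label{limit}
There is a random vector $\gamma^*$, with positive entries and finite moments, for which Theorem \ref{t2}{\rm(i)} holds. Each moment of $\gamma^{h,T}$ is bounded uniformly in $1\le T\le h^{-2}$. Moreover, $\gamma^{h,T}\Longrightarrow\gamma^*$ as $T\to\infty$ with $T\le h^{-2}$.
\end{proposition}

\begin{proof}
Let $T=R^2\le h^{-2}$ and $T'\in[T,4T]$. By Lemma \ref{ref}(ii), we can apply Lemma \ref{compare} to the configuration $\bar\eta_{T'-T}$. This couples $\gamma^{h,T}$ and $\gamma^{h,T'}$ so that they differ with probability $O(T^{-1/64})$. By Lemma \ref{ref}(i) and the Cauchy-Schwarz inequality, their moments of any given order differ by $O(T^{-1/200})$. We sum these bounds along the times $4^iT$. This gives the uniform bound on the moments, and
\begin{equation}
\label{tv}
d_{\rm TV}\big(\gamma^{h,T},\gamma^{h,T'}\big)\lesssim T^{-1/64}\;,\qquad1\le T\le T'\le h^{-2}\;.
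\end{equation}

We next show that $\gamma^{h,T}\Longrightarrow\gamma^{0,T}$ as $h\to0$, for fixed $T$. Consider the free paths up to time $T$. Take $M$ large, and then $M'$ large. With probability close to one, uniformly in $h$, the following hold.
\begin{itemize}
\item No $A$ path goes above $M$, and no $B$ path goes below $-M$.
\item At least $m+1$ paths of type $A$ stay in $[-3M,-M)$, and at least $m+1$ paths of type $B$ stay in $(M,3M]$.
\item No path starting outside $[-M',M']$ visits $[-3M,3M]$.
\end{itemize}
On this event the spacings are determined by the finitely many paths starting in $[-M',M']$. By Donsker's theorem, we may realize these paths so that they converge uniformly to the Brownian ones. Two Brownian paths cross immediately after they first meet, and two lattice paths cannot cross without meeting. So the first meeting times of the pairs of opposite types converge. Their limits are almost surely distinct and different from $T$. The order of these times determines the survivors, and the convergence follows.

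Total variation distance is lower semicontinuous under weak convergence. Hence \eqref{tv} holds for $h=0$ and all $T'\ge T$, and $\gamma^{0,T}$ converges in total variation, at the stated rate, to a limit $\gamma^*$. The entries of $\gamma^{0,T}$ are almost surely positive, so those of $\gamma^*$ are too. The joint limit follows from \eqref{tv}, by comparison with a large fixed time. The moments of $\gamma^*$ are finite by Fatou's lemma.
\end{proof}

\section{The gaps}
\label{sec:7}

\subsection{Walls near a simple zero}

Fix $L\ge1$, $\kappa=10^{-4}$ and $\delta=\kappa/10$. Let $N$ be large, $h\le1/N$ and $s_*\in[N^2/2,N^2]$. Consider a deterministic configuration $\xi$ and a function $g\in C^2(\bb R)$ such that, with $w$ as in \eqref{mass},
\begin{equation}
\label{hyp}
\begin{aligned}
[\,|\xi|\,]_N&\le Nw\;,&|P_{s_*}\xi-g|&\le w&&\text{on }h\bb Z\;,\\
|g'|&\le w\;,&|g''|&\le w/N&&\text{on }\bb R\;.
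\end{aligned}
\end{equation}
A zero $y_0$ of $g$ is \emph{regular} if $|y_0|\le2LN$ and its slope $J=|g'(y_0)|$ is at least $\frac12N^{-\kappa}$. We set
\[
I(y_0)=[y_0-N^{2\kappa},y_0+N^{2\kappa}]\;,\qquad R=N^{1/10}\;.
\]

\begin{proposition}
\label{zero}
Assume \eqref{hyp} with $K\le N^\delta$. Consider at time $s_*$ the process started from $\xi$.
\begin{itemize}
\item[\rm(i)] For every $q$, with probability $1-O(N^{-q})$, each point $y\in[-3LN,3LN]$ which lies in a gap satisfies $|g(y)|\lesssim N^{2\delta}$. On this event, a gap which comes within distance $\sqrt N$ of a regular zero $y_0$ is contained in $I(y_0)$.
\item[\rm(ii)] If $y_0$ is a regular zero, the number of particles in $I(y_0)$ has $L^2$ norm $O(N^{5\kappa})$.
\item[\rm(iii)] If $y_0$ is a regular zero, there is a coupling such that, with probability $1-O(N^{-1/400})$, exactly one gap is contained in $I(y_0)$ and its spacings equal $J^{-1/2}\gamma^{h\sqrt J,R^2}$.
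\end{itemize}
\end{proposition}

\begin{proof}
On $[-4LN,4LN]$ we have $w\lesssim N^\delta$.

(i) Choose a grid of lattice points in this interval, with mesh between $1$ and $2$. Apply Proposition \ref{minor} at all grid points where $|v_{s_*}|\ge N^\delta w$. Suppose that $|g(y)|>CN^{2\delta}$, with $C$ large. Then this condition holds, with the same sign, at every grid point within distance $6$ of $y$. So $[y-5,y+5]$ contains particles strictly on both sides of $y$, and all its particles have the same type. Thus $y$ lies in no gap.

If $y_0$ is regular and $N^{2\kappa}\le|y-y_0|\le\sqrt N$, Taylor's formula gives $|g(y)|\ge\frac12J|y-y_0|\ge\frac14N^\kappa$. Since gaps are intervals, the second assertion follows.

(ii) On $I(y_0)$ we have $|v_{s_*}|+w\lesssim N^{2\kappa+\delta}$. The claim follows from \eqref{dens}.

(iii) Exchanging the types if necessary, assume that $g'(y_0)=-J$. Put
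\[
R_1=R/\sqrt J\;,\qquad\ell=R^{7/8}/\sqrt J\;,\qquad s_1=s_*-R_1^2\;.
\]
Then $1\le\ell\le R_1\le\sqrt N$. By \eqref{lip} and \eqref{hyp}, for $s\in[s_1,s_*]$,
\[
|v_s(y)+J(y-y_0)|\lesssim w(y)\big(1+(y-y_0)^2/R_1^2\big)\;.
\]
Let $y_1$ be a lattice point closest to $y_0$. Proposition \ref{apriori}, with $\theta=\sfp_{\ell^2}$, gives
\begin{align*}
\bb E\,[\,|\eta_{s_1}|\,]_{R_1}(y_1)&\lesssim N^\epsilon(JR_1+K)\;,\\
\bb E\,\big[\,|P_{\ell^2}\eta_{s_1}+J(\iota-y_1)|\,\big]_{R_1}(y_1)&\lesssim K+N^\epsilon(K+JR^{1/8})^{1/2}\;.
\end{align*}
Move the origin to $y_1$, and multiply lengths by $\sqrt J$ and times by $J$. Densities are then divided by $\sqrt J$, and the lattice spacing becomes $h\sqrt J\le1/R$. For the rescaled configuration $\eta_{s_1}$, the two quantities bounded in \eqref{flat} have means $O(N^\epsilon R)$ and $O(N^\epsilon R^{1/16})$. So this configuration is $R$-flat with probability $1-O(N^\epsilon R^{-1/32})$, and Lemma \ref{compare} applies to it.

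We return to the original units. The gap given by that lemma lies within distance $CR^{1/8}/\sqrt J<\sqrt N$ of $y_0$. On the event in (i), it is therefore contained in $I(y_0)$. Since $R^{1/20}/\sqrt J$ is much larger than $N^{2\kappa}$, the interval in Lemma \ref{compare} covers $I(y_0)$. Hence no other gap is contained in $I(y_0)$.
\end{proof}

\subsection{The two initial conditions}

We rescale the process on $\bb Z$ by multiplying lengths by $h$ and times by $h^2$. In both cases below, the time $t$ becomes $N^2$.

In the \emph{separated} case, take $N=t^{1/4}$, $h=t^{-1/4}$ and $s_*=N^2$. Let $\xi$ be the initial configuration, and set
\[
g(y)=NU(y/N)\;,\qquad U(u)=\rho_A-(\rho_A+\rho_B)\int_{-\infty}^u\phi_1\;.
\]

In the \emph{mixed} case, take $N=t^{1/8}$, $h=t^{-3/8}$ and $s_*=N^2/2$. Let $\xi$ be the configuration at the rescaled time $N^2/2$, and set $g(y)=NG(y/N)$.

The following lemma is proved in Appendix \ref{sec:A}.

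\begin{lemma}
\label{K}
In the mixed case, $G$ can be coupled with $\eta_0$ so that the least $K\ge1$ for which \eqref{hyp} holds satisfies $\|K\|_p\lesssim N^\epsilon$ for all $p$ and $\epsilon$. Given $\eta_0$, the process is independent of $G$. The same bound on $K$ holds in the separated case.
\end{lemma}

In particular, $\bb P(K>N^\delta)$ is smaller than any power of $N$. On the event $K\le N^\delta$ we apply Proposition \ref{zero}, conditionally on $\xi$ and $g$.

\medskip\noindent\textbf{Proof of Theorem \ref{t1}.}
Let $F$ be a continuous function of the spacings with $|F(\gamma)|\le1+\gamma_0$. We claim that
\begin{equation}
\label{main}
\sqrt t\,n_t\,\bb E\,F\big(t^{-3/8}\gamma(t)\big)\longrightarrow\frac1{2\pi}\,\bb E\,F\big(\mc J^{-1/2}\gamma^*\big)\;,\qquad\mc J^2=\frac{\rho Z}{\sqrt{8\pi}}\;.
\end{equation}
The choice $F=1$ gives the limit of $\sqrt t\,n_t$, and bounded functions $F$ then give (ii). The choice $F=\gamma_0$ gives (iii), because $\bb E\,Z^{-1/4}=\Gamma(3/4)$.

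We work in the rescaled units. Let $W=[0,h\lfloor L\sqrt t\rfloor]$, whose length is $LN$ up to an error $h$. Define
\[
Q=\sum_{\text{walls}}F(\gamma)\,\frac{|[X_0,X_1]\cap W|}{\gamma_0}\;.
\]
By translation invariance,
\begin{equation}
\label{EQ}
\bb E\,Q=\lfloor L\sqrt t\rfloor\,n_t\,\bb E\,F\big(t^{-3/8}\gamma(t)\big)\;.
\end{equation}
A wall whose gap meets $W$ contributes at most $1+|[X_0,X_1]\cap W|$ in absolute value. Hence $|Q|\lesssim\sqrt t$ always. We may thus restrict to $K\le N^\delta$ and to the event in Proposition \ref{zero}(i). Let $Y$ be the set of regular zeros $y_0$ with $I(y_0)\subset W$. By the bound on $g''$, the intervals $I(y_0)$ of distinct regular zeros are disjoint.

We first discard the gaps which meet $W$ and are not contained in any $I(y_0)$ with $y_0\in Y$. They are of two kinds.

Suppose that such a gap contains a point $y\in W$ with $|g'(y)|>N^{-\kappa}$. Since $|g(y)|\lesssim N^{2\delta}$ and $|g''|\lesssim N^{\delta-1}$, there is a regular zero $y_0$ within distance $CN^{2\delta+\kappa}$ of $y$. The gap is then contained in $I(y_0)$. As $y_0\notin Y$, this interval contains an endpoint of $W$. The mean number of zeros with that property is $O(N^{2\kappa-1})$. By Proposition \ref{zero}(ii), the number of these gaps and their contribution to $Q$ have mean $O(N^{7\kappa-1})$.

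For any other discarded gap, all points within distance one of its intersection with $W$ belong to
\[
\mc D=\big\{y\in[-1,LN+1]\colon|g(y)|\le N^{3\delta},\ |g'(y)|\le2N^{-\kappa}\big\}\;.
\]
The total length of these intersections is at most the Lebesgue measure $|\mc D|$. At most one of these gaps has $X_0\notin W$, and if there is one then $|\mc D|\ge1$. Each of the others has a particle at $X_0$, and $[X_0-1,X_0+1]\subset\mc D$. By \eqref{dens}, the conditional mean number of such particles is $O(N^{4\delta}|\mc D|)$. Since $G(u)$ and $G'(u)$ are independent nondegenerate Gaussian variables,
\[
\bb E|\mc D|\lesssim N\cdot N^{3\delta-1}\cdot N^{-\kappa}\;.
\]
So the number of these gaps and their contribution to $Q$ have mean $O(N^{7\delta-\kappa})$, which tends to zero.

We turn to the gaps contained in $I(y_0)$, for $y_0\in Y$. Define
\[
\Phi_N(J)=\bb E\,F\big(J^{-1/2}\gamma^{h\sqrt J,R^2}\big)\quad\text{if }h\sqrt J\le1/R\;,
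\]
and $\Phi_N(J)=0$ otherwise. By Proposition \ref{zero}(ii), (iii) and the Cauchy-Schwarz inequality, the conditional mean of their contribution to $Q$ is $\Phi_N(J)+O(N^{5\kappa-1/800})$. The error tends to zero, and the mean cardinality of $Y$ is bounded. Thus
\begin{equation}
\label{EQ2}
\bb E\,Q=\bb E\Big(\mathbf 1_{\{K\le N^\delta\}}\sum_{y_0\in Y}\Phi_N(|g'(y_0)|)\Big)+o(1)\;.
\end{equation}
By Proposition \ref{limit}, $|\Phi_N(J)|\lesssim1+J^{-1/2}$, and $\Phi_N(J)\to\Phi(J)=\bb E\,F(J^{-1/2}\gamma^*)$ for each $J>0$.

The process $G$ is smooth and stationary, with $\operatorname{Var}G(0)=2\rho/\sqrt{8\pi}$ and $\operatorname{Var}G'(0)=\frac14\operatorname{Var}G(0)$. Its zeros are almost surely simple. For measurable $f\ge0$, the Kac-Rice formula \cite{AW} reads
\[
\bb E\sum_{u\in[0,L]\colon G(u)=0}f(|G'(u)|)=\frac{L\,\bb E\big(|G'(0)|\,f(|G'(0)|)\big)}{\sqrt{2\pi\operatorname{Var}G(0)}}=\frac L{2\pi}\,\bb E\,f(\mc J)\;.
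\]
This is finite for $f(J)=1+J^{-1/2}$. Now $g'(y)=G'(y/N)$, and the law of $G$ does not depend on $N$. The sums in \eqref{EQ2} are therefore uniformly integrable, and $\bb E\,Q\to\frac L{2\pi}\bb E\,\Phi(\mc J)$. With \eqref{EQ}, this proves \eqref{main}.

We have also shown that, with probability tending to one, each zero of $g$ in $W$ has exactly one gap within distance $N^{2\kappa}$, and no other gap meets $W$. As $L$ is arbitrary and the system is translation invariant, the convergence of the point processes in (i) follows. \qed

\medskip\noindent\textbf{Proof of Theorem \ref{t2}.}
In view of Proposition \ref{limit}, only (ii) remains. Take $L\ge\max(1,|\alpha|)$. Then $y_0=\alpha N$ is a regular zero of $g$, with slope $j$. By Proposition \ref{zero}(iii) and Lemma \ref{K}, we can arrange that
\[
j^{1/2}t^{-1/4}\gamma(t)=\gamma^{h\sqrt j,R^2}
\]
with probability $1-O(N^{-1/400})$. Proposition \ref{limit} gives the convergence in law.

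For the moments it is enough to show that $\|D\|_p\lesssim N^\epsilon$ for all $p$ and $\epsilon$, where $D$ is the largest rescaled distance of $X_{-m},\dots,X_{m+1}$ from $y_0$. For $C\le r\le N$ we have $|g(y_0\pm r)|\asymp r$. By \eqref{noise} and Lemma \ref{K}, the argument of Lemma \ref{ref}(i) gives
\[
\bb P(D>r+2)\lesssim(N^\epsilon r^{-1/2})^p\;.
\]
In particular, $\bb P(D>N+2)$ is smaller than any power of $N$. Finally, let $r\ge N^2$. Outside an event of probability $C\rme^{-c\sqrt r}$, no free $B$ path reaches $y_0-r$, at least $m+1$ free $A$ paths stay in $[y_0-2r,y_0-r)$, and the symmetric statements hold on the right. These particles survive, so $D\le2r$. The three bounds together give the required estimate. \qed

\appendix

\section{}
\label{sec:A}

\subsection{Proof of Lemma \ref{react}}

For nonnegative random variables, write $U\preceq V$ if $\bb E\,U\lesssim\bb E\,V$ and $U\le C(V+Y)$ for some $Y\ge0$ whose moments are all bounded by constants. This relation implies $\|U\|_p\lesssim\|V\|_p+\chi_p$. It is transitive, and it is preserved by integration against a measure of bounded mass.

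Let $X$ be a sum of conditionally independent variables with values in $[0,1]$, and let $\mu$ be its conditional mean. Then $\bb E\,\rme^{X-2\mu}\le1$ and $\bb E\,\rme^{\mu/2-X}\le1$. Hence
\begin{equation}
\label{ber}
X\preceq\mu\qquad\text{and}\qquad\mu\preceq X\;.
\end{equation}

The variable $\ell\,[\eta^-_{s+\tau}]_\ell(y)$ is bounded by such a sum over the free paths of the $B$ particles present at time $s$. The conditional mean of this sum is $\ell\,[P_\tau\eta_s^-]_\ell(y)\lesssim\ell\,[\eta^-_s]_\Lambda(y)$. Thus $[\eta^-_{s+\tau}]_\ell(y)\preceq[\eta^-_s]_\Lambda(y)$, which gives \eqref{D}.

To prove \eqref{A}, let $u\in[s,s+S]$. Let $n_u(y')$ be the smaller of the numbers of $A$ and $B$ particles in $[y'-\ell,y'+\ell]$ at time $u$. Then
\[
\theta_\ell*\eta_u^-=(\theta_\ell*\eta_u)^-+\min(\theta_\ell*\eta_u^+,\theta_\ell*\eta_u^-)\le(\theta_\ell*\eta_u)^-+Cn_u/\ell\;.
\]
By the first part of the proof and \eqref{W1},
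\begin{equation}
\label{a1}
[\eta^-_{s+S}]_\Lambda(y)\preceq\big[(\theta_\ell*\eta_u)^-\big]_\Lambda(y)+\ell^{-1}[n_u]_\Lambda(y)\;.
\end{equation}

Let $r$ be the counting measure of the reactions in time and space. Form $n_u(y')$ disjoint pairs of opposite types in $[y'-\ell,y'+\ell]$. Call a pair successful if its free paths meet within time $\ell^2$, before either leaves $[y'-3\ell,y'+3\ell]$. The pairs are successful independently, each with probability at least $c>0$. Here $c$ is uniform in $\ell/h\ge1$, by the invariance principle. In a successful pair at least one particle reacts no later than the meeting time, and each reaction removes two particles. By \eqref{ber},
\[
n_u(y')\preceq r\big((u,u+\ell^2]\times[y'-3\ell,y'+3\ell]\big)\;.
\]
Averaging in $u$ and $y'$, we obtain
\begin{equation}
\label{a2}
\frac1S\int_s^{s+S}\!\rmd u\;\ell^{-1}[n_u]_\Lambda(y)\preceq\frac{\ell^2}S\int k_\Lambda(y-y')\,r\big((s,s+2S]\times\rmd y'\big)\;.
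\end{equation}

Each reaction removes a $B$ particle. So the last integral is at most the sum, over the $B$ particles present at time $s$, of the maximum of $k_\Lambda(y-\cdot)$ along the free path during a time $2S$. Since $S\le\Lambda^2$, the mean of this maximum is at most a constant times the value at the starting point. By \eqref{ber}, the integral is $\preceq[\eta^-_s]_\Lambda(y)$. We now average \eqref{a1} over $u$, insert \eqref{a2} and take norms. This gives \eqref{A}. \qed

\subsection{Proof of Lemma \ref{K}}

The bounds on $g'$ and $g''$ are immediate in the separated case. In the mixed case they hold because the suprema of $|G'|$ and $|G''|$ on a unit interval have moments of all orders.

For the other two conditions in \eqref{hyp}, it suffices to prove that for $y\in h\bb Z$ and all $p,\epsilon$,
\begin{equation}
\label{point}
\big\|[\,|\xi|\,]_N(y)\big\|_p\lesssim N^{1+\epsilon}\;,\qquad\|P_{s_*}\xi(y)-g(y)\|_p\lesssim N^\epsilon\log(2+|y|)\;.
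\end{equation}
Indeed, divide by $1+|y|/N$ and sum the $p$-th powers over $y$. Since $1/h$ is a power of $N$, this loses a factor $N^{C/p}$ and a logarithm in the norm, and $p$ is arbitrary.

In the rest of the proof we use the original units, on $\bb Z$, unless we say otherwise. For both initial conditions, $P_t\eta_0(x)-\bb E\,P_t\eta_0(x)$ is a centered Poisson integral with $L^p$ norm $O(t^{-1/4})$. In the separated case, $\bb E\,P_t\eta_0(x)=U(x/\sqrt t)+O(t^{-1/2})$ by the Berry-Esseen theorem, and the initial density has bounded moments. After rescaling, this gives \eqref{point}.

Consider the mixed case. For $s\ge1$, apply \eqref{dens} at the origin, conditionally on $\eta_0$, with unit of length $s^{1/4}$ and with $s^{1/4}$ in the role of $N$. In those units, both the least constant in \eqref{mass} and the heat evolution of $\eta_0$ at the final time have bounded moments. By translation invariance we obtain, in the original units,
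\begin{equation}
\label{decay}
\big\|[\,|\eta_s|\,]_\sigma(x)\big\|_p\lesssim(1+s)^{\epsilon-1/4}\qquad\text{for }\sigma\ge\max(1,s^{1/4})\;.
\end{equation}
For $s\le1$ this follows from \eqref{D}. Taking $s=t/2$ and $\sigma=\sqrt t$ gives the first bound in \eqref{point}.

Next, \eqref{M} with $\theta=\sfp_{t/2}$ and \eqref{decay} give
\begin{equation}
\label{early}
\|P_{t/2}\eta_{t/2}(x)-P_t\eta_0(x)\|_p^2\lesssim t^{-3/2}\int_0^{t/2}\!\rmd s\,(1+s)^{\epsilon-1/4}+t^{-2}\lesssim t^{\epsilon-3/4}\;.
\end{equation}

Let $\Sigma$ be the step function on $\bb R$ with $\Sigma(0)=0$ and jump $\eta_0(x)$ at each $x\in\bb Z$. The jumps are independent, identically distributed and centered, with variance $2\rho$ and exponential moments. By the Koml\'os-Major-Tusn\'ady theorem \cite{KMT}, there is a two sided standard Brownian motion $b$ such that, for every $p$,
\[
\|\Sigma(x)-\sqrt{2\rho}\,b(x)\|_p\lesssim\log(2+|x|)\;.
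\]
We take the dynamics independent of $b$ given $\eta_0$, and define
\[
G(u)=t^{1/4}\sqrt{2\rho}\int\phi_t(u\sqrt t-x)\,\rmd b(x)\;.
\]
This process has covariance $2\rho\,\phi_2$, as required.

The local limit theorem gives $|\sfp_t-\phi_t|\lesssim t^{-3/2}$ on $\bb Z$, so the difference has $\ell^2(\bb Z)$ norm $O(t^{-3/4})$. Replacing $\sfp_t$ by $\phi_t$ in $P_t\eta_0(x)$ therefore costs $O(t^{-3/4})$ in $L^p$. We then integrate by parts and use $\int_{\bb R}|\phi_t'|\lesssim t^{-1/2}$. The result is
\[
\|P_t\eta_0(x)-t^{-1/4}G(x/\sqrt t)\|_p\lesssim t^{-1/2}\log(t+|x|)\;.
\]
The rescaling multiplies densities by $t^{3/8}$. The last bound and \eqref{early} thus give the second bound in \eqref{point}. \qed

\begin{thebibliography}{99}

\bibitem{ALHS} M. Araujo, H. Larralde, S. Havlin, H.E. Stanley, \emph{Scaling anomalies in reaction front dynamics of confined systems}. Phys. Rev. Lett. \textbf{71} (1993), 3592.

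\bibitem{AW} J.-M. Aza\"is, M. Wschebor, \emph{Level sets and extrema of random processes and fields}. Wiley, 2009.

\bibitem{BHC} G.T. Barkema, M.J. Howard, J.L. Cardy, \emph{Reaction-diffusion front for $A+B\to\emptyset$ in one dimension}. Phys. Rev. E \textbf{53} (1996), R2017.

\bibitem{BR} E. Ben-Naim, S. Redner, \emph{Inhomogeneous two-species annihilation in the steady state}. J. Phys. A \textbf{25} (1992), L575.

\bibitem{BBB} L. Bertini, S. Brassesco, P. Butt\`a, \emph{Front fluctuations for the stochastic Cahn-Hilliard equation}. Braz. J. Probab. Stat. \textbf{29} (2015), 336--371.

\bibitem{BL1} M. Bramson, J.L. Lebowitz, \emph{Asymptotic behavior of densities for two-particle annihilating random walks}. J. Stat. Phys. \textbf{62} (1991), 297--372.

\bibitem{BL2} M. Bramson, J.L. Lebowitz, \emph{Spatial structure in low dimensions for diffusion limited two-particle reactions}. Ann. Appl. Probab. \textbf{11} (2001), 121--181.

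\bibitem{Bu} D.L. Burkholder, \emph{Distribution function inequalities for martingales}. Ann. Probab. \textbf{1} (1973), 19--42.

\bibitem{CRS} M. Cabezas, L.T. Rolla, V. Sidoravicius, \emph{Recurrence and density decay for diffusion-limited annihilating systems}. Probab. Theory Related Fields \textbf{170} (2018), 587--615.

\bibitem{C} S.J. Cornell, \emph{Refined simulations of the reaction front for diffusion-limited two-species annihilation in one dimension}. Phys. Rev. E \textbf{51} (1995), 4055--4064.

\bibitem{CD} S. Cornell, M. Droz, \emph{Steady-state reaction-diffusion front scaling for $mA+nB\to$ [inert]}. Phys. Rev. Lett. \textbf{70} (1993), 3824.

\bibitem{GR} L. G\'alfi, Z. R\'acz, \emph{Properties of the reaction front in an $A+B\to C$ type reaction-diffusion process}. Phys. Rev. A \textbf{38} (1988), 3151.

\bibitem{KMT} J. Koml\'os, P. Major, G. Tusn\'ady, \emph{An approximation of partial sums of independent RV's, and the sample DF. I, II}. Z. Wahrsch. Verw. Gebiete \textbf{32} (1975), 111--131; \textbf{34} (1976), 33--58.

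\bibitem{LC} B.P. Lee, J. Cardy, \emph{Scaling of reaction zones in the $A+B\to0$ diffusion-limited reaction}. Phys. Rev. E \textbf{50} (1994), R3287.

\bibitem{LLP} E. Lenglart, D. L\'epingle, M. Pratelli, \emph{Pr\'esentation unifi\'ee de certaines in\'egalit\'es de la th\'eorie des martingales}. S\'eminaire de Probabilit\'es XIV, Lecture Notes in Math. \textbf{784}, Springer, 1980, 26--48.

\bibitem{LR1} F. Leyvraz, S. Redner, \emph{Spatial organization in the two-species annihilation reaction $A+B\to0$}. Phys. Rev. Lett. \textbf{66} (1991), 2168.

\bibitem{LR2} F. Leyvraz, S. Redner, \emph{Spatial structure in diffusion-limited two-species annihilation}. Phys. Rev. A \textbf{46} (1992), 3132.

\bibitem{OZ} A.A. Ovchinnikov, Ya.B. Zeldovich, \emph{Role of density fluctuations in bimolecular reaction kinetics}. Chem. Phys. \textbf{28} (1978), 215.

\bibitem{TW} D. Toussaint, F. Wilczek, \emph{Particle-antiparticle annihilation in diffusive motion}. J. Chem. Phys. \textbf{78} (1983), 2642.

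\end{thebibliography}

\end{document}
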